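\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[ruled,noend,linesnumbered]{algorithm2e}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\tO}{\tilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\mathsf{wt}}
\newcommand{\est}{\hat{\delta}}
\newcommand{\rel}{\Leftarrow}
\newcommand{\alg}[1]{\textnormal{\textsc{#1}}}

\title{Stretch-3 Distance Oracles in Truly Subquadratic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Thorup and Zwick showed that every weighted undirected graph with $n$ vertices and $m$ edges has a distance oracle of stretch $2k-1$ and size $O(kn^{1+1/k})$. They asked for faster constructions when the stretch is small. For graphs with $m\le n^{2-\Omega(1)}$, Wulff-Nilsen (SODA 2012) obtained truly subquadratic time for $k\ge6$, and Kadria and Roditty (ICALP 2026) did so for $k\ge3$. The case $k=2$ remained open, even with no restriction on the size of the oracle. The best bound for it has been $\tO(\min(m\sqrt n,n^2))$ since 2006.

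In this paper, we settle this last case. For arbitrary non-negative real weights, we construct an oracle with stretch exactly $3$, size $O(n^{3/2})$ and constant query time in expected time $O(n^{\eps}(m^{3/11}n^{16/11}+n^{1.95}))$, for any constant $\eps>0$. This is truly subquadratic whenever $m$ is. For unweighted graphs, we obtain expected time $O(m+n^{1.95+\eps})$. These exponents use $\omega\le9/4$, but any matrix multiplication exponent $\omega<3$ suffices to break the quadratic barrier. Our starting point is the method of Saha and Ye for approximate all pairs shortest paths, which combines searches in sparse subgraphs with rectangular matrix products. We show how to confine such products to small balls, so that they can be used below quadratic time.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $G=(V,E)$ be an undirected graph with $n$ vertices, $m$ edges and shortest path metric $\delta$. A \emph{distance oracle} of stretch $\alpha$ is a data structure that answers a query $(u,v)$ with a value $\est(u,v)$ satisfying $\delta(u,v)\le\est(u,v)\le\alpha\,\delta(u,v)$. Thorup and Zwick \cite{TZ05} constructed oracles with stretch $2k-1$, size $O(kn^{1+1/k})$ and query time $O(k)$ in expected time $O(kmn^{1/k})$. The first non-trivial member of this family has stretch $3$ and size $O(n^{3/2})$. Both parameters are essentially optimal: stretch below $3$ requires $\Omega(n^2)$ bits, and stretch below $5$ requires $\Omega(n^{3/2})$ bits \cite{TZ05}.

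The construction time is less well understood, and Thorup and Zwick posed its improvement for small stretch as an open problem. Time $\tO(n^2)$ was achieved by Baswana and Sen \cite{BS06} for unweighted graphs and by Baswana and Kavitha \cite{BK10} for weighted graphs. This matches the time in which Cohen and Zwick \cite{CZ01} compute a $3$-approximation of all pairs shortest paths (APSP). Unlike an APSP algorithm, however, an oracle does not have to write down $n^2$ numbers.

Wulff-Nilsen \cite{WN12} broke the quadratic barrier for every $k\ge6$ and asked about smaller $k$. Kadria and Roditty \cite{KR26} obtained time $\tO(n^{1+2/k}+m^{1-1/(k-1)}n^{2/(k-1)})$ for every $k\ge3$. They left $k=2$ as the only open case of the question \cite[Problem 1]{KR26}, and noted that it is open even if the size of the oracle is unrestricted.

\begin{center}\emph{If $m\le n^{2-\Omega(1)}$, can a stretch-$3$ oracle with $\tO(n^{3/2})$ size and $\tO(1)$ query time\\ be constructed in $n^{2-\Omega(1)}$ time?}\end{center}

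For unweighted graphs, subquadratic constructions are known at the price of an additive error. Baswana, Gaur, Sen and Upadhyay \cite{BGSU08} build an oracle of size $O(n^{3/2})$ with $\est\le3\delta+14$ in time $\tO(m+n^{23/12})$. Improving on Akav and Roditty \cite{AR20}, Chechik and Zhang \cite{CZ22} build one of size $\tO(n^{5/3})$ with $\est\le2\delta+3$ in time $\tO(m+n^{1.987})$. Neither guarantee gives stretch $3$ at distance $2$.

\begin{center}\emph{In unweighted graphs, is $O(m+n^{2-\Omega(1)})$ time possible with stretch $3$ and no additive error?}\end{center}

\subsection{Our Contributions}

We answer both questions affirmatively. Table~\ref{tbl:results} compares our bounds with earlier ones. Throughout, $\omega$ is the exponent of matrix multiplication. Our algorithms are Las Vegas: the bounds on stretch, size and query time always hold.

\begin{table}[ht]
\centering
\begin{tabular}{|l|l|c|c|c|}
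\hline
Work & Graphs & Estimate & Size & Construction time\\
\hline
\cite{TZ05} & weighted & $3\delta$ & $n^{3/2}$ & $m\sqrt n$\\
\cite{BK10} & weighted & $3\delta$ & $n^{3/2}$ & $n^2$\\
Theorem~\ref{thm:weighted} & weighted & $3\delta$ & $n^{3/2}$ & $m^{3/11}n^{16/11}+n^{1.95}$\\
\hline
\cite{BGSU08} & unweighted & $3\delta+14$ & $n^{3/2}$ & $m+n^{23/12}$\\
\cite{CZ22} & unweighted & $2\delta+3$ & $n^{5/3}$ & $m+n^{1.987}$\\
Theorem~\ref{thm:unweighted} & unweighted & $3\delta$ & $n^{3/2}$ & $m+n^{1.95}$\\
\hline
\end{tabular}
\caption{Oracles of small stretch. Logarithmic factors, and a factor $n^\eps$ in our running times, are omitted. Our rows use $\omega\le9/4$ \cite{Ope26,ABZ26}.}
\label{tbl:results}
\end{table}

\subsubsection{Weighted Graphs (Sections \ref{sec:blocks} and \ref{sec:weighted})}

\begin{theorem}\label{thm:weighted}
Let $\eps>0$ be a constant and let $G$ be an undirected graph with non-negative real weights. A distance oracle for $G$ with stretch $3$, size $O(n^{3/2})$ and query time $O(1)$ can be constructed in expected time
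\[
O\left(n^{2+\eps}\left(\frac{m}{n^2}\right)^{\frac{3-\omega}{5-\omega}}+n^{2-\frac{3-\omega}{24-4\omega}+\eps}\right).
\]
\end{theorem}

With $\omega\le9/4$, the time is $O(n^{1.95+\eps})$ for all $m\le n^{109/60}$. It improves polynomially on the previous bound for $m=n^\mu$ whenever $1.45<\mu<2$. The answer to the open problem does not depend on the recent progress on $\omega$. For example, the older bound $\omega<2.372$ \cite{DWZ23} gives time $O(m^{0.238}n^{1.524+\eps}+n^{1.957})$.

\subsubsection{Unweighted Graphs (Section \ref{sec:unweighted})}

\begin{theorem}\label{thm:unweighted}
Let $\eps>0$ be a constant and let $G$ be an undirected, unweighted graph. A distance oracle for $G$ with stretch $3$, size $O(n^{3/2})$ and query time $O(1)$ can be constructed in expected time $O\big(m+n^{2-\frac{3-\omega}{24-4\omega}+\eps}\big)$.
\end{theorem}

This is linear time for every graph with at least $n^{1.951}$ edges. We do not obtain linear time on dense weighted graphs, and we do not know whether matrix multiplication can be avoided.

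\subsubsection{Techniques}

We build on an idea that Saha and Ye \cite{SY24} developed for approximate APSP. The algorithms of Dor, Halperin and Zwick \cite{DHZ00} search from a hierarchy of dominating sets, using sparser subgraphs for larger sets. Saha and Ye carry out the one expensive step of these searches by a rectangular matrix product indexed by dominating sets. They then return the result to Dijkstra's algorithm as edges $s\times V$ out of each source $s$.

Two obstacles prevent a direct use of this idea for oracles. First, the product that we need involves the $n\times n$ adjacency matrix, which is too large to write down. Our main tool, Lemma~\ref{lem:blocks}, partitions the vertices into blocks so that, apart from few exceptions, the relevant paths through a block end in one small ball. The large product then splits into many small dense products. Second, an approximate $(\min,+)$ product would give stretch $3+\eps$. We show that in both places where a product is needed, a $(\min,\max)$ product can be arranged to err only by an amount that the stretch analysis can absorb.

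\subsection{Other Related Work}

The sampling hierarchy, bunches and truncated searches that we use are due to Thorup and Zwick \cite{TZ05}, and the sets of light edges to Baswana and Kavitha \cite{BK10}. Tables between pivots appear in \cite{BGSU08,WN12,KR26}. Connecting a pair through the pivot of an intermediate vertex, and relaxing pivot estimates across a heavy edge, are both used in work on $n$-pairs shortest paths \cite{CHL25,KRV26}. Our blocks come from a clustering with shifted distances, in the manner of Miller, Peng and Xu \cite{MPX13}, with ball radii as the shifts.

Bringmann, K\"unnemann and W\k{e}grzycki \cite{BKW19} related approximate $(\min,+)$ products to $(\min,\max)$ products. Saggi and Sapir \cite{SS26} recently used $(\min,\max)$ products, and also products with pivot-dependent offsets, to obtain stretch exactly $2$ for weighted APSP in superquadratic time. The way we avoid a loss of $\eps$ in the stretch is closely related to these ideas.

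Chechik \cite{Che15} improved the size and query time of the Thorup--Zwick oracles for general $k$. Chechik, Lifshitz, Kadria and Roditty \cite{CLKR26} obtain better stretch for large $k$ by allowing polynomial query time. Alman and Vassilevska Williams \cite{AV26} recently gave a truly subcubic algorithm for the exact $(\min,+)$ product, which we do not need.

\section{Preliminaries}

Graphs are simple and undirected, and $\wt(x,y)\ge0$ is the weight of the edge $(x,y)$. A weight occupies one word, and weights can be added, subtracted and compared in constant time. The notation $\tO$ hides factors polylogarithmic in $n$, and $n$ is assumed to be sufficiently large. We also assume that $G$ is connected. Otherwise, we store the component of each vertex and join the components by a tree of unit edges, which changes no distance within a component.

An entry $X(u,v)$ of a table is \emph{feasible} if $X(u,v)\ge\delta(u,v)$. We write $X(u,v)\rel w$ for the update $X(u,v)\gets\min(X(u,v),w)$, and apply this notation entrywise to tables. Unspecified entries are $\infty$. A function $f:V\to\mathbb R$ is \emph{Lipschitz} if $|f(x)-f(y)|\le\delta(x,y)$ for all $x,y$.

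\begin{definition}\label{def:hierarchy}
Let $L$ be a constant multiple of $6$ and let $g=n^{1/L}$. Set $A_0=V$ and $A_L=\emptyset$. For $0<i<L$, obtain $A_i$ by keeping each vertex of $A_{i-1}$ independently with probability $1/g$.

The \textbf{pivot} $p_i(u)$ is a vertex of $A_i$ nearest to $u$, and $r_i(u)=\delta(u,p_i(u))$, with $r_L(u)=\infty$. The \textbf{ball} of $u$ is $B_i(u)=\{v:\delta(u,v)<r_i(u)\}$.

An edge $(x,y)$ is \textbf{$i$-heavy} if $\wt(x,y)\ge\max(r_i(x),r_i(y))$. The set of all other edges is $E_i$.
\end{definition}

We restart if $A_{L-1}$ is empty, so pivots exist for every $i<L$. One run of Dijkstra's algorithm per level computes all $p_i$, $r_i$ and $E_i$. Each $r_i$ with $i<L$ is Lipschitz. Moreover, $r_i\le r_{i+1}$, and hence $E_i\subseteq E_{i+1}$. The next three lemmas are standard \cite{TZ05,BK10,KR26}, and Appendix~\ref{app:proofs} contains their proofs.

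\begin{lemma}\label{lem:sizes}
With high probability, for all $u\in V$ and $0\le i\le k\le L$ with $i<L$,
\[
|A_i|=\Theta(n/g^i),\qquad |B_k(u)\cap A_i|=\tO(g^{k-i}),\qquad |E_k|=\tO(ng^k).
\]
In addition, $\mathbb E|B_k(u)|\le g^k$.
\end{lemma}

\begin{lemma}\label{lem:heavy}
If a shortest path between $u$ and $z$ contains an $i$-heavy edge, then $r_i(u)\le\delta(u,z)$ and $r_i(z)\le\delta(u,z)$.
\end{lemma}

\begin{lemma}\label{lem:search}
\begin{enumerate}
\item Let $q\in V$, and let $f$ be Lipschitz or identically $\infty$, with each value available in constant time. The set $C=\{x:\delta(q,x)<f(x)\}$ and the distances from $q$ to its members can be computed in time $\tO(1+\sum_{x\in C}\deg(x))$.
\item Let $i\le k$ and $i<L$. The sets $B_k(v)\cap A_i$ for all $v$, with the distances from $v$ to their members, can be computed in time $\tO(n+|E_k|g^{k-i})$ with high probability.
\end{enumerate}
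\end{lemma}

The $(\min,\max)$ product of two matrices is defined by $(X\odot Y)(u,v)=\min_z\max(X(u,z),Y(z,v))$.

\begin{theorem}[Duan and Pettie \cite{DP09}]\label{thm:minmax}
For every constant $0<\eta<(3-\omega)/2$, the $(\min,\max)$ product of two $b\times b$ matrices over $\mathbb R\cup\{\infty\}$ can be computed in time $O(b^{3-\eta})$.
\end{theorem}

We fix such an $\eta$ and set $\gamma=\eta/(1+\eta)$. Note that $\eta<1/2$ and $\gamma<1/3$. Let $N_1,N_2\ge b$. By padding and cutting into squares, matrices of dimensions at most $N_1\times b$ and $b\times N_2$ can be multiplied in time
\begin{equation}\label{eq:rect}
O(N_1N_2\,b^{1-\eta}).
\end{equation}
We omit rows of the left factor and columns of the right factor that have no finite entry.

\section{Localizing Matrix Products}\label{sec:blocks}

Consider paths that start at some vertex $u$, pass through a fixed vertex $x$, and have length less than $r_k(u)$. After reaching $x$, such a path can continue for less than $r_k(u)-\delta(u,x)$. We compare this remaining length with the largest one among a random sample of starting vertices. Few starting vertices exceed that value. For all the others, the rest of the path lies in the ball of a single sampled vertex.

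\begin{lemma}\label{lem:blocks}
Let $k<L$ and let $1\le b\le n$ be an integer. There is an $\tO(m)$ time algorithm $\alg{Blocks}(k,b)$ that returns a Lipschitz function $\lambda$ and a partition $\mathcal Q$ of $V$ into blocks of size at most $b$. Call $u$ \textbf{exceptional for $x$} if
\[
r_k(u)-\delta(u,x)>\lambda(x).
\]
With high probability, the following hold.
\begin{enumerate}
\item There are $\tO(n/b)$ blocks.
\item For each $x$, only $\tO(b)$ vertices are exceptional for $x$.
\item For each block $Q$, the set $\Gamma(Q)=\{y:\delta(x,y)<\lambda(x)\text{ for some }x\in Q\}$ has size $\tO(g^k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z$ contain one fixed vertex, and every other vertex with probability $1/b$, independently of each other and of the hierarchy. Define
\[
\lambda(x)=\max_{c\in Z}\big(r_k(c)-\delta(c,x)\big).
\]
This is a maximum of Lipschitz functions, so it is Lipschitz. Let $R=\max_c r_k(c)$, and join a new source to each $c\in Z$ by an edge of weight $R-r_k(c)$. The distance from the source to $x$ is $R-\lambda(x)$. Thus one run of Dijkstra's algorithm gives $\lambda(x)$ and a maximizer $c(x)$ for every $x$. Group the vertices by $c(x)$, and cut each group into blocks of size $b$ and at most one smaller block. This gives at most $n/b+|Z|$ blocks, and a Chernoff bound proves Property 1.

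Fix $x$ and list the vertices $u$ in non-increasing order of $r_k(u)-\delta(u,x)$. This order does not depend on $Z$. Every exceptional vertex precedes the first member of $Z$ in the list. With high probability, that member is among the first $O(b\log n)$ vertices. A union bound over $x$ proves Property 2.

Finally, let $c$ be the common value of $c(x)$ on $Q$. If $x\in Q$ and $\delta(x,y)<\lambda(x)$, then
\[
\delta(c,y)<\delta(c,x)+\lambda(x)=r_k(c).
\]
Hence $\Gamma(Q)\subseteq B_k(c)$, and Property 3 follows from Lemma~\ref{lem:sizes}.
\end{proof}

\section{A Subquadratic Construction for Weighted Graphs}\label{sec:weighted}

This section proves Theorem~\ref{thm:weighted}. Set $h=L/2$ and $\kappa=L/3$, so that $g^h=n^{1/2}$ and $g^\kappa=n^{1/3}$. We aim to save a factor $t=g^a$ over quadratic time. The integer $a\ge1$ is chosen in Section~\ref{sec:together}, and satisfies
\begin{equation}\label{eq:t}
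t\le n^{1/12}\qquad\text{and}\qquad t^{1/\eta}\le n^{1/3}.
\end{equation}
Until then, running times hold with high probability, and all other statements hold for every outcome of the sampling.

\paragraph{High Level Overview}
Define the \emph{level} of a pair $\{u,v\}$ as the largest $\ell$ with $\min(r_\ell(u),r_\ell(v))\le\delta(u,v)$. Then $0\le\ell<L$ and
\begin{equation}\label{eq:level}
\delta(u,v)<\min(r_{\ell+1}(u),r_{\ell+1}(v)).
\end{equation}
If $r_\ell(u)\le\delta(u,v)$, the detour through $p_\ell(u)$ has stretch $3$. However, searching $E_{\ell+1}$ from all of $A_\ell$ takes at least quadratic time. We can afford to search only $E_{\ell-a}$, and must cross the missing edges in some other way.

Call a pair \emph{high} if its level is at least $h+a$, and \emph{low} otherwise. For a high pair, a missing edge provides a nearby pivot in $A_h$, and there is room to store an estimate from this pivot to every vertex. Section~\ref{sec:high} computes these estimates. There are only $\tO(tn^{3/2})$ low pairs, so we have time to consider them individually, although we cannot store them all. Section~\ref{sec:low} either finds their exact distance or routes them through pivots in $A_\kappa$ at both ends.

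\paragraph{The Oracle}
We store the pivots, their distances, and three kinds of tables:
\begin{enumerate}
\item an $A_j\times V$ array $T_j$ for each $h\le j<L$, initialized by $T_j(p_j(u),u)=r_j(u)$ for all $u$;
\item an $A_\kappa\times A_\kappa$ array $W$;
\item a dictionary $H$, which holds only keys $(u,v)$ with $v\in B_h(u)$.
\end{enumerate}
We answer $0$ if $u=v$. Otherwise, $\est(u,v)$ is the minimum, over both orders of $u$ and $v$, of
\begin{equation}\label{eq:query}
H(u,v),\qquad r_\kappa(u)+W(p_\kappa(u),p_\kappa(v))+r_\kappa(v),\qquad \min_{h\le j<L}\big(r_j(u)+T_j(p_j(u),v)\big).
\end{equation}
If all entries are feasible, the triangle inequality gives $\est(u,v)\ge\delta(u,v)$.

\medskip
Both halves of the construction use the following subroutine. It connects $u$ to $v$ through the pivot of a vertex that is far enough from both of them.

\begin{lemma}\label{lem:join}
Let $i,j<L$ and $i\le k\le L$. There is an algorithm $\alg{Join}(i,j,k)$ that returns a feasible $A_j\times V$ table $Y$ in time $\tO((|E_k|+n|A_j|)g^{k-i})$, with the following guarantee. Suppose that $\delta(u,v)<\min(r_k(u),r_k(v))$, and that a vertex $z$ on a shortest path from $u$ to $v$ has $r_i(z)\le\min(\delta(u,z),\delta(z,v))$. Then
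\[
Y(p_j(u),v)\le r_j(u)+\delta(u,v)+2r_i(z).
\]
\end{lemma}

\begin{proof}
Compute all sets $B_k(v)\cap A_i$ by Lemma~\ref{lem:search}. For $s\in A_j$, $q\in A_i$ and $v\in V$, let
\begin{align*}
X(s,q)&=\min\{r_j(u)+\delta(u,q):p_j(u)=s,\ q\in B_k(u)\},\\
Y(s,v)&=\min\{X(s,q)+\delta(q,v):q\in B_k(v)\cap A_i\}.
\end{align*}
Finite entries are lengths of walks, so both tables are feasible. One pass over the computed sets fills $X$, and each entry of $Y$ takes $\tO(g^{k-i})$ time.

For the guarantee, let $q=p_i(z)$. Then
\[
\delta(u,q)\le\delta(u,z)+r_i(z)\le\delta(u,z)+\delta(z,v)<r_k(u).
\]
So $q\in B_k(u)$, and by symmetry $q\in B_k(v)$. Hence $Y(p_j(u),v)\le r_j(u)+\delta(u,q)+\delta(q,v)$, and the last two terms sum to at most $\delta(u,v)+2r_i(z)$.
\end{proof}

\subsection{High Pairs}\label{sec:high}

\begin{proposition}\label{prop:high}
Algorithm~\ref{alg:high} keeps all entries feasible and ensures $\est(u,v)\le3\delta(u,v)$ for every high pair. It runs in time $\tO(g\,(mt^{1/\eta}+n^2/t))$.
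\end{proposition}

\paragraph{High Level Overview}
A path with no heavy edge is found by a sparse search. A path with two heavy edges has a vertex between them to which Lemma~\ref{lem:join} applies. The difficult case is a single heavy edge. Here we follow the pattern of \cite{SY24}: search a sparse graph, cross the edge by a matrix product, and resume the search. Using a $(\min,\max)$ product overestimates the length. We compensate by starting from the endpoint nearer to the heavy edge.

\paragraph{Algorithm}
The procedure $\alg{Spread}(j)$ runs Dijkstra's algorithm from every $s\in A_j$ in the graph $(V,E_{j-a}\cup(s\times V))$, where the added edge $(s,v)$ has weight $T_j(s,v)$. It writes the resulting distances back into $T_j(s,\cdot)$.

\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{$\alg{HighPairs}$}\label{alg:high}
$b\gets\lceil t^{1/\eta}\rceil$\;
\textbf{Phase 1: Levels with Few Pivots}\;
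\For{$h\le j<L$ with $n/g^j\le b$}{
 $T_j(s,\cdot)\gets\delta(s,\cdot)$ for all $s\in A_j$, by Dijkstra's algorithm in $G$\;
}
\textbf{Phase 2: Paths with Two Heavy Edges}\;
\For{$h+a\le\ell<L$}{
 $T_{\ell-a}\rel\alg{Join}(\ell-2a,\ell-a,\ell+1)$\;
}
\textbf{Phase 3: Paths with at Most One Heavy Edge}\;
\For{$h\le j<L$ with $n/g^j>b$}{
 $\alg{Spread}(j)$\;
 $(\lambda,\mathcal Q)\gets\alg{Blocks}(j+1,b)$\;
 \For{all $u,x,y$ with $u$ exceptional for $x$ and $(x,y)\in E$}{
  $T_j(p_j(u),y)\rel r_j(u)+\delta(u,x)+\wt(x,y)$\label{line:high-exc}\;
 }
 \For{$Q\in\mathcal Q$}{
  form $M$ with $M(x,y)=\wt(x,y)$ for edges $(x,y)$ with $x\in Q$, $\wt(x,y)<\lambda(x)$\;
  $T_j\rel2\,(T_j[A_j,Q]\odot M)$\label{line:high-product}\;
 }
 $\alg{Spread}(j)$\;
}
\end{algorithm}

Here $T_j[A_j,Q]$ consists of the columns of $T_j$ indexed by $Q$. Since $b\ge g$, every level $j$ of Phase 3 has $j+1<L$, as Lemma~\ref{lem:blocks} requires.

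\paragraph{Correctness}
\begin{proof}
Line~\ref{line:high-product} preserves feasibility because
\[
2\max(T_j(s,x),\wt(x,y))\ge T_j(s,x)+\wt(x,y)\ge\delta(s,y).
\]
The other updates preserve it by the triangle inequality and Lemma~\ref{lem:join}.

Let $\{u,v\}$ have level $\ell\ge h+a$, and let $P$ be a shortest path between $u$ and $v$. Note that an $(\ell-a)$-heavy edge is also $(\ell-2a)$-heavy. The query tries both orders, so we may exchange the names $u$ and $v$ in each case below.

\medskip\noindent\textbf{Case 1: $P$ has no $(\ell-a)$-heavy edge.}
Name the endpoints so that $r_\ell(u)\le\delta(u,v)$. Since $P\subseteq E_{\ell-a}$, either Phase 1 or $\alg{Spread}(\ell)$ gives $T_\ell(p_\ell(u),v)\le r_\ell(u)+\delta(u,v)$. Thus $\est(u,v)\le2r_\ell(u)+\delta(u,v)\le3\delta(u,v)$.

\medskip\noindent\textbf{Case 2: $P$ has an $(\ell-a)$-heavy edge $e$ and an $(\ell-2a)$-heavy edge $e'\ne e$.}
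Name the endpoints so that $e$ comes before $e'$ on the way from $u$ to $v$. Let $z$ be the later endpoint of $e$. Lemma~\ref{lem:heavy}, applied on both sides of $z$, gives
\[
r_{\ell-a}(u)\le\delta(u,z),\qquad r_{\ell-2a}(z)\le\min(\delta(u,z),\delta(z,v)).
\]
Together with \eqref{eq:level}, this verifies the hypotheses of Lemma~\ref{lem:join} in Phase 2. Therefore
\begin{align*}
\est(u,v)&\le\delta(u,v)+2r_{\ell-a}(u)+2r_{\ell-2a}(z)\\
&\le\delta(u,v)+2\delta(u,z)+2\delta(z,v)=3\delta(u,v).
\end{align*}

\medskip\noindent\textbf{Case 3: $P$ has an $(\ell-a)$-heavy edge $(x,y)$, and its other edges lie in $E_{\ell-2a}$.}
Name the vertices so that $u,x,y,v$ appear in this order and $\alpha=\delta(u,x)$ is at most $\beta=\delta(y,v)$. Let $w=\wt(x,y)$, so that $\delta(u,v)=\alpha+w+\beta$. Choose $j<L$ with
\begin{equation}\label{eq:j}
r_j(u)\le\alpha+w<r_{j+1}(u),
\end{equation}
and let $s=p_j(u)$. Lemma~\ref{lem:heavy} gives $j\ge\ell-a\ge h$. If level $j$ belongs to Phase 1, then $\est(u,v)\le2r_j(u)+\delta(u,v)\le3\delta(u,v)$. So assume that it belongs to Phase 3.

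The edges of $P$ other than $(x,y)$ lie in $E_{\ell-2a}\subseteq E_{j-a}$. Hence the first call to $\alg{Spread}(j)$ gives $T_j(s,x)\le r_j(u)+\alpha$. We claim that, just before the second call,
\begin{equation}\label{eq:cross}
T_j(s,y)\le2\max(r_j(u)+\alpha,\,w).
\end{equation}
If $u$ is exceptional for $x$, Line~\ref{line:high-exc} gives the stronger bound $r_j(u)+\alpha+w$. Otherwise, \eqref{eq:j} gives $w<r_{j+1}(u)-\alpha\le\lambda(x)$. Then $M(x,y)=w$ for the block containing $x$, and Line~\ref{line:high-product} gives \eqref{eq:cross}.

The second call to $\alg{Spread}(j)$ extends this estimate from $y$ to $v$ at cost $\beta$. Using first $r_j(u)\le\alpha+w$ and then $\alpha\le\beta$, we get
\begin{align*}
\est(u,v)&\le r_j(u)+2\max(r_j(u)+\alpha,\,w)+\beta\\
&\le(\alpha+w)+2(2\alpha+w)+\beta=3w+5\alpha+\beta\le3\delta(u,v).\qedhere
\end{align*}
\end{proof}

\paragraph{Time Complexity}
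\begin{proof}
There are $O(1)$ levels. Phase 1 has $O(b)$ sources and takes $\tO(mb)$ time. In Phase 2, $|A_{\ell-a}|=O(\sqrt n)$, so Lemma~\ref{lem:join} gives time $\tO((m+n^{3/2})gt^2)$. This is within the claimed bound, since $t^2\le t^{1/\eta}$ and $n^{3/2}t^2\le n^2/t$ by \eqref{eq:t}.

In Phase 3, $\alg{Spread}(j)$ takes time $\tO((n/g^j)\cdot ng^{j-a})=\tO(n^2/t)$. For each $u$, we find the vertices $x$ for which $u$ is exceptional, together with $\delta(u,x)$, by Lemma~\ref{lem:search} with $q=u$ and $f(x)=r_{j+1}(u)-\lambda(x)$. Each $x$ is found by $\tO(b)$ searches. Hence these searches and Line~\ref{line:high-exc} take $\tO(mb)$ time in total.

One pass over the edges finds the finite entries of all matrices $M$. For a block $Q$, they lie in columns from $\Gamma(Q)$. The product for $Q$ therefore has $O(n/g^j)$ rows, inner dimension at most $b$, and $\tO(g^{j+1})$ columns. We have $b<n/g^j$, and $b\le\sqrt n\le g^{j+1}$ by \eqref{eq:t}. By \eqref{eq:rect}, all products together take time
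\[
\tO\left(\frac nb\cdot\frac n{g^j}\cdot g^{j+1}\cdot b^{1-\eta}\right)=\tO\left(\frac{gn^2}{b^\eta}\right)=\tO\left(\frac{gn^2}{t}\right).\qedhere
\]
\end{proof}

\subsection{Low Pairs}\label{sec:low}

In this subsection, we abbreviate
\[
\rho=r_{h+a},\qquad D=g^{h+a}=t\sqrt n,\qquad r=r_\kappa,\qquad p=p_\kappa.
\]
A pair $\{u,v\}$, possibly with $u=v$, is low exactly when $\delta(u,v)<\min(\rho(u),\rho(v))$.

\begin{proposition}\label{prop:low}
Algorithm~\ref{alg:low} keeps all entries feasible and ensures $\est(u,v)\le3\delta(u,v)$ for every low pair. It runs in time $\tO(m+n^2/t+nD^{2-\gamma})$.
\end{proposition}

\paragraph{High Level Overview}
Call a pair $\{x,y\}$ \emph{short} if $x=y$ or $\delta(x,y)<\max(r(x),r(y))$, and \emph{long} otherwise. There are only $\tO(n^{4/3})$ short pairs. This lets us enumerate the low paths that consist of a short piece, an edge and another short piece.

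For a long pair, the distance bounds the pivot distance of both ends. A path with three long pieces can thus pay for three detours to pivots, and Lemma~\ref{lem:join} handles it. Every remaining path is the concatenation of two enumerated paths, at a vertex $z$ with $\delta(u,z)\ge r(u)$ and $\delta(z,v)\ge r(v)$. We search for $z$ by a matrix product. After the detours to $p(u)$ and $p(v)$, the allowed error is $2(\delta(u,v)-r(u)-r(v))$, which may be zero. We therefore subtract $r(u)$ and $r(v)$ before multiplying, so that the error is proportional to what is left.

\paragraph{Algorithm}
A symmetric table $F$ is \emph{local} if each of its finite entries satisfies
\[
\delta(u,v)\le F(u,v)<\min(\rho(u),\rho(v)).
\]
The finite entries in row $u$ then lie in $B_{h+a}(u)$, so there are $\tO(D)$ of them. We store only these entries. To \emph{offer} a value $w\ge\delta(u,v)$ to $F(u,v)$ means to perform $F(u,v)\rel w$ and $F(v,u)\rel w$, provided that $w<\min(\rho(u),\rho(v))$.

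For a value $w\ge\delta(u,v)$, the procedure $\alg{Record}(u,v,w)$ performs
\[
H(u,v)\rel w\quad\text{if }w<r_h(u),\qquad T_h(p_h(u),v)\rel r_h(u)+w\quad\text{otherwise}.
\]
Both updates are feasible, and the first occurs only if $v\in B_h(u)$. After either update,
\begin{equation}\label{eq:record}
\est(u,v)\le3w.
\end{equation}

\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{$\alg{LowPairs}$}\label{alg:low}
\textbf{Phase 1: Two Short Pieces and an Edge}\;
compute all short pairs and their distances\;
offer $0$ to $F_0(x,x)$ for $x\in V$, and $\wt(x,y)$ to $F_0(x,y)$ for $(x,y)\in E$\;
\For{$i=1,2$}{
 \For{all $u,x,v$ with $\{u,x\}$ short and $F_{i-1}(x,v)<\infty$}{
  offer $\delta(u,x)+F_{i-1}(x,v)$ to $F_i(u,v)$\;
 }
}
$F\gets F_2$, and call $\alg{Record}(u,v,F(u,v))$ for every finite entry\;
\textbf{Phase 2: Three Long Pieces}\;
$Y\gets\alg{Join}(\kappa,\kappa,h+a)$\;
$W(s,p(v))\rel Y(s,v)+r(v)$ for all $s\in A_\kappa$, $v\in V$\;
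\textbf{Phase 3: Concatenating Two Entries of $F$}\;
$b\gets\lceil D^{1-\gamma}\rceil$ and $(\lambda,\mathcal Q)\gets\alg{Blocks}(h+a,b)$\;
\For{all $u,z,v$ with $\rho(u)-F(u,z)>\lambda(z)$ and $F(z,v)<\infty$}{
 $\alg{Record}(u,v,F(u,z)+F(z,v))$\label{line:low-exc}\;
}
\For{$Q\in\mathcal Q$}{
 form $M$ with $M(u,z)=F(u,z)-r(u)$ whenever $z\in Q$ and $F(u,z)<\lambda(z)$\;
 $C\gets M\odot M^{\mathsf T}$\;
 $W(p(u),p(v))\rel2\,(r(u)+r(v)+C(u,v))$ for every finite entry $C(u,v)$\label{line:low-product}\;
}
\end{algorithm}

The tables $F_0,F_1,F_2$ are local by construction. The next lemma identifies entries of $F$ that are exact.

\begin{lemma}\label{lem:exact}
Let $\{u,v\}$ be a low pair and let $P$ be a shortest path from $u$ to $v$.
\begin{enumerate}
\item Every pair of vertices of $P$ is low.
\item Let $x,y\in P$, where $y$ equals $x$ or directly follows it. If $\{u,x\}$ and $\{y,v\}$ are short, then $F(u,v)=\delta(u,v)$.
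\end{enumerate}
\end{lemma}

\begin{proof}
Let $x$ appear no later than $y$ on $P$. Since $\rho$ is Lipschitz,
\[
\delta(x,y)\le\delta(u,v)-\delta(u,x)<\rho(u)-\delta(u,x)\le\rho(x).
\]
The same argument from $v$ gives $\delta(x,y)<\rho(y)$, which proves the first claim. In particular, an offer of the exact distance between two vertices of $P$ is never rejected. For the second claim, we thus have $F_0(x,y)=\delta(x,y)$. The short pair $\{u,x\}$ then gives $F_1(y,u)=F_1(u,y)=\delta(u,y)$. Finally, the short pair $\{v,y\}$ gives $F_2(v,u)=\delta(u,v)$.
\end{proof}

\paragraph{Correctness}
\begin{proof}
Only the feasibility of Line~\ref{line:low-product} needs an argument. If $z$ attains $C(u,v)$, then
\begin{align*}
\delta(p(u),p(v))&\le r(u)+F(u,z)+F(v,z)+r(v)\\
&=2r(u)+2r(v)+M(u,z)+M(v,z)\le2\,(r(u)+r(v)+C(u,v)).
\end{align*}
This holds even if some entries of $M$ are negative.

Let $\{u,v\}$ be a low pair with shortest path $P$, directed from $u$ to $v$. If the pair is short, Lemma~\ref{lem:exact} with $x=y=v$ gives $F(u,v)=\delta(u,v)$, and \eqref{eq:record} finishes the proof. Otherwise, let $y$ be the first vertex of $P$ with $\{u,y\}$ long, and let $z$ be the last vertex of $P$ with $\{z,v\}$ long. Then $y\ne u$, and the predecessor of $y$ forms a short pair with $u$. Likewise $z\ne v$, and every vertex after $z$ forms a short pair with $v$.

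\medskip\noindent\textbf{Case 1: $y$ comes strictly after $z$.}
Here $\{y,v\}$ is short. Lemma~\ref{lem:exact}, applied to the edge entering $y$, gives $F(u,v)=\delta(u,v)$. We conclude by \eqref{eq:record}.

\medskip\noindent\textbf{Case 2: $y$ comes no later than $z$, and $\{y,z\}$ is long.}
The three long pairs give
\[
r(u)\le\delta(u,y),\qquad r(y)\le\min(\delta(u,y),\delta(y,z)),\qquad r(v)\le\delta(z,v).
\]
Since $\delta(y,z)\le\delta(y,v)$, Lemma~\ref{lem:join} applies with intermediate vertex $y$. After Phase 2,
\begin{align*}
\est(u,v)&\le\delta(u,v)+2\,(r(u)+r(y)+r(v))\\
&\le\delta(u,v)+2\,(\delta(u,y)+\delta(y,z)+\delta(z,v))=3\delta(u,v).
\end{align*}

\medskip\noindent\textbf{Case 3: $y$ comes no later than $z$, and $\{y,z\}$ is short.}
The pairs $\{u,z\}$ and $\{z,v\}$ are low. Apply Lemma~\ref{lem:exact} to the first with the edge entering $y$, and to the second with the edge leaving $z$. As $\{u,y\}$ and $\{z,v\}$ are long, we get
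\begin{equation}\label{eq:halves}
F(u,z)=\delta(u,z)\ge r(u),\qquad F(v,z)=\delta(v,z)\ge r(v).
\end{equation}
If $u$ or $v$ is exceptional for $z$, Line~\ref{line:low-exc} records the exact distance for one order of the pair, and \eqref{eq:record} applies. Otherwise,
\[
F(v,z)=\delta(u,v)-\delta(u,z)<\rho(u)-\delta(u,z)\le\lambda(z),
\]
and symmetrically $F(u,z)<\lambda(z)$. So $M(u,z)$ and $M(v,z)$ are finite for the block containing $z$. By \eqref{eq:halves}, both are non-negative, and therefore
\[
C(u,v)\le M(u,z)+M(v,z)=\delta(u,v)-r(u)-r(v).
\]
Line~\ref{line:low-product} now gives $W(p(u),p(v))\le2\delta(u,v)$. Using \eqref{eq:halves} once more,
\[
\est(u,v)\le r(u)+2\delta(u,v)+r(v)\le3\delta(u,v).\qedhere
\]
\end{proof}

\paragraph{Time Complexity}
\begin{proof}
During the construction, we keep $H$ and the local tables in balanced search trees. Distinct vertices $x,y$ form a short pair exactly when $y\in B_\kappa(x)$ or $x\in B_\kappa(y)$. There are $\tO(n^{4/3})$ such pairs, and Lemma~\ref{lem:search} with $i=0$ and $k=\kappa$ finds them in time $\tO(n^{5/3})$. Each short pair makes $\tO(D)$ offers. Thus Phase 1 takes time $\tO(m+n^{4/3}D)=\tO(m+tn^{11/6})$.

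By Lemma~\ref{lem:join}, Phase 2 takes time $\tO((nD+n^{5/3})D/n^{1/3})=\tO(tn^{11/6})$. By \eqref{eq:t}, we have $tn^{11/6}\le n^2/t$.

In Phase 3, one pass over $F$ finds the pairs with $\rho(u)-F(u,z)>\lambda(z)$. Since $F$ is feasible, each such $u$ is exceptional for $z$. Line~\ref{line:low-exc} is therefore executed $\tO(nbD)$ times. For a block $Q$, the finite entries of $M$ lie in rows from $\Gamma(Q)$, and $|\Gamma(Q)|=\tO(D)$. By \eqref{eq:rect}, the products and Line~\ref{line:low-product} take total time $\tO((n/b)D^2b^{1-\eta})=\tO(nD^2/b^\eta)$. Since $(1-\gamma)\eta=\gamma$, both $nbD$ and $nD^2/b^\eta$ are $O(nD^{2-\gamma})$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:weighted}}\label{sec:together}

\begin{proof}
Sample the hierarchy and run Algorithms~\ref{alg:high} and~\ref{alg:low}. Every pair is high or low, so Propositions~\ref{prop:high} and~\ref{prop:low} give stretch $3$. At the end, convert $H$ into a static hash table of linear size with constant worst-case lookup time, which takes expected linear time \cite{FKS84}. The query \eqref{eq:query} then takes time $O(L)=O(1)$.

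\medskip\noindent\textbf{Parameters.}
Take $L\ge24/\eta$, so that in particular $L\ge48$. Set
\[
t_0=\min\left((n^2/m)^\gamma,\ n^{\gamma/(6-2\gamma)}\right)>1,\qquad a=\lceil\log_g t_0\rceil.
\]
Then $a\ge1$ and $t_0\le t\le gt_0$. Since $\gamma/(6-2\gamma)=\eta/(6+4\eta)\le1/16$, we have $t\le n^{1/48+1/16}=n^{1/12}$ and $t^{1/\eta}\le n^{1/24+1/6}\le n^{1/3}$. This verifies \eqref{eq:t}.

Since $1+1/\eta=1/\gamma$, the two terms in the definition of $t_0$ give, respectively,
\[
mt_0^{1/\eta}\le n^2/t_0\qquad\text{and}\qquad n\,(t_0\sqrt n)^{2-\gamma}\le n^2/t_0.
\]
With high probability, the total time is therefore $\tO(g^{1+1/\eta}\,n^2/t_0)$. As $\eta$ tends to $(3-\omega)/2$,
\[
\gamma\to\frac{3-\omega}{5-\omega}\qquad\text{and}\qquad\frac{\gamma}{6-2\gamma}\to\frac{3-\omega}{24-4\omega}.
\]
Choose $\eta$ so that $n^2/t_0$ is within a factor $n^{\eps/2}$ of its limit, and then choose $L$ with $(1+1/\eta)/L<\eps/2$. This gives the claimed time.

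\medskip\noindent\textbf{Size.}
By Lemma~\ref{lem:sizes}, with high probability the arrays $T_j$ have $O(n^{3/2})$ entries and $W$ has $O(n^{4/3})$ entries. The dictionary $H$ has at most $\sum_u|B_h(u)|$ keys. This sum has expectation at most $n^{3/2}$, so it is at most $4n^{3/2}$ with probability at least $3/4$. Thus the two algorithms meet both the time bound and the size bound with probability at least $1/2$. We restart whenever either bound is exceeded, which at most doubles the time in expectation.
\end{proof}

\section{Linear Time for Dense Unweighted Graphs}\label{sec:unweighted}

We now prove Theorem~\ref{thm:unweighted}. We use the following form of the $(2,1)$-spanner of Baswana, Kavitha, Mehlhorn and Pettie \cite{BKMP10}, proved in Appendix~\ref{app:proofs}.

\begin{lemma}\label{lem:spanner}
Let $G$ be unweighted and let $\sqrt n\le\Delta\le n$. In expected time $O(m)$, we can compute:
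\begin{enumerate}
\item a non-empty set $Z_\Delta$ of size $\tO(n/\Delta)$ and, for each $x$ with $\deg(x)\ge\Delta$, a center $c_\Delta(x)\in Z_\Delta$ at distance at most $1$ from $x$;
\item a subgraph $S_\Delta$ with $\tO(n\Delta)$ edges that contains every edge with an endpoint of degree below $\Delta$, and in which any $x,y$ are at distance at most $\min(3\delta(x,y),\,2\delta(x,y)+1)$.
\end{enumerate}
\end{lemma}

\paragraph{High Level Overview}
We delete the edges between vertices of very high degree and apply Theorem~\ref{thm:weighted} to the rest. Suppose that a shortest path uses a deleted edge. If an endpoint of the path has high degree, we handle its first edge exactly and use a spanner for the remainder. Otherwise, a spanner contains the first and last edges of the path, and this saving pays for a detour to a small dominating set.

\paragraph{Algorithm}
Apply Lemma~\ref{lem:spanner} with $\Delta_0=n^{0.5}$, $\Delta_1=n^{0.6}$ and $\Delta_2=n^{0.7}$. Denote the outputs for $\Delta_i$ by $Z_i,c_i,S_i$.

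In Phase 1, let $G'$ consist of the edges with an endpoint of degree below $\Delta_2$. Construct the oracle of Theorem~\ref{thm:weighted} for $G'$.

In Phase 2, create a $Z_1\times V$ table $Y_1$. Set $Y_1(c_1(x),y)=2$ for every edge $(x,y)$ with $\deg(x)\ge\Delta_1$. Then update each row $s$ by Dijkstra's algorithm in $S_0\cup(s\times V)$, where the added edges have weights $Y_1(s,\cdot)$.

In Phase 3, use one breadth-first search to find, for every $u$, a nearest vertex $\pi(u)\in Z_2$ and its distance $d_u$. Create a $Z_2\times V$ table with $Y_2(\pi(u),u)=d_u$. Update each row $s$ in the same way, using $S_1\cup(s\times V)$.

A query returns the minimum, over both orders of $u$ and $v$, of the answer for $G'$, the value $d_u+Y_2(\pi(u),v)$, and, if $\deg(u)\ge\Delta_1$, the value $1+Y_1(c_1(u),v)$.

\paragraph{Correctness}
\begin{proof}
Both tables are feasible and $G'$ is a subgraph of $G$, so no answer is too small. Let $P$ be a shortest path between $u\ne v$, and let $d$ be its length.

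\medskip\noindent\textbf{Case 1: $P\subseteq G'$.}
The oracle of Phase 1 returns at most $3d$.

\medskip\noindent\textbf{Case 2: an endpoint, say $u$, has degree at least $\Delta_1$.}
Let $y$ follow $u$ on $P$. Phase 2 starts with $Y_1(c_1(u),y)=2$, and $S_0$ has a path from $y$ to $v$ of length at most $3(d-1)$. Hence $\est(u,v)\le1+2+3(d-1)=3d$.

\medskip\noindent\textbf{Case 3: $P\not\subseteq G'$, and both endpoints have degree below $\Delta_1$.}
Some edge $(x,y)$ of $P$ has both degrees at least $\Delta_2$. Neither $x$ nor $y$ is an endpoint of $P$, so $d\ge3$. Name the vertices so that $\delta(u,x)\le(d-1)/2$. Then $d_u\le\delta(u,x)+1\le(d+1)/2$. The first and last edges of $P$ lie in $S_1$, so $u$ and $v$ are at distance at most $2+2(d-2)+1=2d-1$ in $S_1$. Phase 3 gives $\est(u,v)\le2d_u+2d-1\le3d$.
\end{proof}

\paragraph{Time Complexity}
\begin{proof}
The three calls to Lemma~\ref{lem:spanner}, the construction of $G'$, the initial assignments and the breadth-first search take $O(m)$ expected time. The searches take time $\tO(n^{0.4}\cdot n^{1.5})$ in Phase 2 and $\tO(n^{0.3}\cdot n^{1.6})$ in Phase 3. Both are $\tO(n^{1.9})$, which is within the bound because $\frac{3-\omega}{24-4\omega}\le\frac1{16}$.

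The graph $G'$ has at most $n^{1.7}$ edges. Since $0.3\cdot\frac{3-\omega}{5-\omega}\ge\frac{3-\omega}{24-4\omega}$, the second term of Theorem~\ref{thm:weighted} bounds the time of Phase 1. Finally, $Y_1$ and $Y_2$ have $\tO(n^{1.4})$ entries, so the size remains $O(n^{3/2})$.
\end{proof}

\appendix
\section{Missing Proofs}\label{app:proofs}

\begin{proof}[Proof of Lemma~\ref{lem:sizes}]
For $i<L$, the expected size of $A_i$ is $n/g^i\ge n^{1/L}$, so the first bound follows from a Chernoff bound. This also gives the second bound for $k=L$.

For $k<L$, condition on $A_i$ and list its vertices by distance from $u$. Each belongs to $A_k$ independently with probability $g^{i-k}$. Every member of $B_k(u)\cap A_i$ precedes all members of $A_k$ in the list. The number of such vertices is $O(g^{k-i}\log n)$ with high probability, and at most $g^{k-i}$ in expectation. Taking $i=0$ gives the bound on $\mathbb E|B_k(u)|$.

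Finally, every edge $(x,y)\in E_k$ has $y\in B_k(x)$ or $x\in B_k(y)$. Hence $|E_k|\le\sum_x|B_k(x)|=\tO(ng^k)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:heavy}]
Let $(x,y)$ be the heavy edge, with $x$ before $y$ on the way from $u$ to $z$. Then $r_i(u)\le\delta(u,x)+r_i(x)\le\delta(u,x)+\wt(x,y)\le\delta(u,z)$. The bound for $z$ is symmetric.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:search}]
Let $x\in C$ and let $y$ lie on a shortest path from $q$ to $x$. Then
\[
\delta(q,y)=\delta(q,x)-\delta(y,x)<f(x)-\delta(y,x)\le f(y),
\]
so $y\in C$. Run Dijkstra's algorithm from $q$, but admit a vertex $x$ to the queue only with a tentative distance below $f(x)$. Only members of $C$ are admitted. Each member is reached with its exact distance, because its shortest paths from $q$ stay in $C$. Only edges incident to $C$ are scanned, which proves the first claim.

For the second claim, run this search from every $q\in A_i$ with $f=r_k$. The search from $q$ reaches $v$ exactly when $q\in B_k(v)$. Consider an edge $(x,y)$ on a shortest path from $q$ to such a vertex $v$, with $x$ before $y$. Then $\wt(x,y)\le\delta(q,y)<r_k(y)$, so the edge lies in $E_k$. The searches may therefore be run in $(V,E_k)$. By Lemma~\ref{lem:sizes}, each vertex is scanned $\tO(g^{k-i})$ times.
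\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:spanner}]
Sample each vertex with probability $3\ln n/\Delta$. With high probability, the sample is non-empty, has size $\tO(n/\Delta)$, and contains a neighbor of every vertex of degree at least $\Delta$. We check this in $O(m)$ time and resample if necessary. Let $Z_\Delta$ be the sample, and let $c_\Delta(x)$ be a sampled neighbor of $x$. The vertices with the same center form a \emph{cluster}.

Let $S_\Delta$ contain all edges with an endpoint of degree below $\Delta$, all edges $(x,c_\Delta(x))$, and one edge from each vertex to each cluster in which it has a neighbor. These $\tO(n\Delta+n^2/\Delta)=\tO(n\Delta)$ edges are found by one pass over the adjacency lists.

If $\deg(x)<\Delta$, all edges at $x$ lie in $S_\Delta$. Otherwise, $S_\Delta$ joins $c_\Delta(x)$ to $x$ by one edge, and to each neighbor of $x$ by at most two edges. So every edge at $x$ can be replaced by at most three edges of $S_\Delta$, and every two-edge path with middle vertex $x$ by at most four. Replacing the edges of a shortest path one at a time gives the bound $3\delta(x,y)$. Replacing them two at a time gives the bound $2\delta(x,y)+1$.
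\end{proof}

\end{document}
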